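\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\auto}{\mathfrak{B}}
\newcommand{\co}{\mathfrak{m}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\past}{\mathrm{past}}
\newcommand{\fut}{\mathrm{fut}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Lip}{Lip}

\title{Exponential mixing and deterministic homogenization\\ for typical partially hyperbolic systems}
\author{Claude}
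\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the slow variable in $\dot x=a(x,y)+\eps^{-1}b(x,y)$, $\dot y=\eps^{-2}g(y)$ when the fast flow is a suspension over a volume preserving partially hyperbolic diffeomorphism. Such diffeomorphisms are known to be typically ergodic, but a diffusion limit needs quantitative information that ergodicity does not supply.

We prove that, in every dimension, a $C^1$ open and dense set of center bunched, volume preserving, partially hyperbolic $C^2$ diffeomorphisms is exponentially mixing of all orders. For each diffeomorphism in this set and every roof function, the slow variable converges to an It\^o diffusion with explicit coefficients, whether or not the fast flow is mixing.
\end{abstract}

\section{Introduction}\label{s:intro}

Take a flow $\phi_t$ on a compact manifold $\Omega$, draw $y_0$ from an ergodic invariant probability measure, and set $y_\eps(t)=\phi_{t/\eps^2}y_0$. This fast motion drives a slow variable in $\R^d$ through
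\begin{equation}\label{e:fastslow}
\dot x_\eps=a(x_\eps,y_\eps)+\eps^{-1}b(x_\eps,y_\eps),\qquad x_\eps(0)=\xi,
\end{equation}
where each $b(x,\cdot)$ has mean zero. The basic question of deterministic homogenization is which chaotic flows make $x_\eps$ converge to a diffusion. Kelly and Melbourne \cite{KM17} reduced it to an iterated central limit theorem and moment bounds for the fast flow. These hold for Axiom~A flows and for flows built over suitable Young towers.

Partially hyperbolic systems form another large open class of chaotic systems. For volume preserving ones, the programme of Pugh and Shub \cite{PuSh} has produced a general qualitative theory. Under a bunching condition, a $C^1$ open and dense set of them is ergodic and even has the K-property \cite{BW,DW}. The proof is a Hopf argument, and it gives neither a rate of mixing nor a central limit theorem. We show that an open and dense set of these systems mixes exponentially, and that homogenization holds for every suspension flow over them.

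\subsection{Partially hyperbolic fast dynamics}

Let $M$ be a closed connected manifold with a smooth volume $\mu$ of total mass one. Write $\co(A)=\|A^{-1}\|^{-1}$. A diffeomorphism $f$ is \emph{partially hyperbolic} if there are a Riemannian metric and a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles such that, at every point,
\[
\|Df|E^s\|<\min\{1,\co(Df|E^c)\},\qquad \max\{1,\|Df|E^c\|\}<\co(Df|E^u).
\]
It is \emph{center bunched} if the metric can be chosen so that also
\[
\|Df|E^s\|\,\|Df|E^c\|<\co(Df|E^c),\qquad \|Df|E^c\|<\co(Df|E^c)\,\co(Df|E^u).
\]
This is the condition of Burns and Wilkinson \cite{BW}. The bundles $E^s,E^u$ are tangent to foliations $W^s,W^u$. The map is \emph{accessible} if any two points are joined by a finite chain of arcs, each lying in a leaf of $W^s$ or $W^u$. Let $\mathcal P$ be the set of center bunched partially hyperbolic $C^2$ diffeomorphisms that preserve $\mu$.

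Given a $C^2$ roof function $\tau:M\to(0,\infty)$ with mean $\bar\tau$, let $\phi_t$ be the suspension flow on
\[
\Omega=\{(y,u):0\le u\le\tau(y)\}/\big((y,\tau(y))\sim(fy,0)\big),
\]
with invariant measure $\mu^\tau=(\mu\times\mathrm{Leb})/\bar\tau$. For $v,w:\Omega\to\R$ put
\[
\tilde v(y)=\int_0^{\tau(y)}v(y,u)\,du,\qquad
J(v,w)(y)=\int_0^{\tau(y)}\!\int_0^u v(y,s)\,w(y,u)\,ds\,du .
\]
We use the function spaces of \cite{KM17}. Thus $b\in C^{\alpha,\kappa}$ means that $x\mapsto b(x,\cdot)$ has finite $C^\alpha$ norm as a map from $\R^d$ to $C^\kappa(\Omega,\R^d)$. The symbol $\alpha+$ stands for some exponent larger than $\alpha$, and a subscript $0$ indicates mean zero on $\Omega$.

\begin{thm}\label{thm:main}
There is a set $\mathcal O\subset\mathcal P$, open and dense in the $C^1$ topology, such that the following hold for every $f\in\mathcal O$ and $\kappa\in(0,1)$.
\begin{itemize}
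\item[(i)] There are $C,c>0$ such that for all $1\le l\le p$, all $\psi_0,\dots,\psi_p\in C^\kappa(M)$ and all integers $n_0\le\dots\le n_p$,
\[
\Big|\operatorname{Cov}_\mu\Big(\prod_{i<l}\psi_i\circ f^{n_i},\ \prod_{i\ge l}\psi_i\circ f^{n_i}\Big)\Big|
\le Ce^{-c(n_l-n_{l-1})}\prod_{i=0}^p\|\psi_i\|_{C^\kappa}.
\]
\item[(ii)] For every roof function $\tau$, the formula
\[
\auto(v,w)=\frac1{\bar\tau}\sum_{n=1}^\infty\int\tilde v\;\tilde w\circ f^n\,d\mu+\frac1{\bar\tau}\int J(v,w)\,d\mu
\]
defines a bounded bilinear form on $C_0^\kappa(\Omega)$.
\item[(iii)] For every roof function $\tau$ and all $a\in C^{1+,0}$, $b\in C_0^{2+,\kappa}$, the solution of \eqref{e:fastslow} converges weakly in $C([0,T],\R^d)$, for each $T>0$, to the It\^o diffusion
\[
dX=\tilde a(X)\,dt+\sigma(X)\,dB,\qquad X(0)=\xi,
\]
whose coefficients are
\begin{align*}
\tilde a^i(x)&=\int a^i(x,\cdot)\,d\mu^\tau+\sum_{k=1}^d\auto\big(b^k(x,\cdot),\partial_kb^i(x,\cdot)\big),\\
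(\sigma\sigma^T)^{ij}(x)&=\auto\big(b^i(x,\cdot),b^j(x,\cdot)\big)+\auto\big(b^j(x,\cdot),b^i(x,\cdot)\big).
\end{align*}
\end{itemize}
\end{thm}

Part (i) is the heart of the theorem. It has no restriction on the dimensions of the three bundles, and it does not assume that $E^c$ is integrable.

\begin{rmk}
Center bunching is automatic when $\dim E^c=1$. It also holds near any partially hyperbolic diffeomorphism that is isometric on $E^c$. Examples are the time-one maps of geodesic and frame flows in negative curvature, and the product of an Anosov map with the identity on any closed manifold. In (ii) and (iii) the roof may be constant, so the flow need not be mixing.
\end{rmk}

\subsection{Explicit conditions}

The set $\mathcal O$ comes from a criterion that applies to an individual map. Say that $f$ is \emph{hyperbolic on average} if there are a continuous invariant splitting $TM=E^-\oplus E^+$ and $N\ge1$ such that
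\begin{equation}\label{e:hyp}
\begin{gathered}
\|Df^N|E^-\|\le\tfrac12\co(Df^N|E^+)\quad\text{at every point},\\
\int\log\|Df^N|E^-\|\,d\mu<0,\qquad\int\log\|Df^{-N}|E^+\|\,d\mu<0 .
\end{gathered}
\end{equation}
For ergodic $\mu$ this is the property called nonuniformly Anosov in \cite{ACW}.

\begin{thm}\label{thm:criterion}
Let $f$ be an accessible, $\mu$-preserving, partially hyperbolic $C^2$ diffeomorphism. Conclusions (i)--(iii) of Theorem~\ref{thm:main} hold in each of the following cases.
\begin{itemize}
\item[(a)] The map $f$ is center bunched and hyperbolic on average.
\item[(b)] On a set of positive volume the center Lyapunov exponents are all negative, or on such a set they are all positive.
\end{itemize}
\end{thm}

\begin{rmk}
Case (b) needs no bunching. We do not know how to remove bunching from Theorem~\ref{thm:main}, or how to obtain density in the $C^2$ topology. Systems with a zero exponent, and flows without a global cross-section, are not treated here.
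\end{rmk}

\subsection{Previous results}

Homogenization without mixing of the flow was developed in \cite{MS,KM16,KM17}, and the moment conditions were later optimized in \cite{CFKMZ}. For partially hyperbolic dynamics, Dolgopyat \cite{D04,D05} proved diffusion limits assuming that unstable plaques equidistribute fast enough.

Rates of mixing are known for several classes of partially hyperbolic systems. These include compact group extensions \cite{D02} and systems whose center is mostly contracting \cite{D00} or mostly expanding \cite{AP}. Carrasco, Obata, Saghin and Yang \cite{COSY} recently treated diffeomorphisms that are expanding on average, using the strong positive recurrence of Buzzi, Crovisier and Sarig \cite{BCS}. See also \cite{CF} for an approach through Dolgopyat estimates, and \cite{DD} for random compositions. The hypotheses in these works ask for a special structure, for a tail estimate, or for hyperbolic behaviour on all unstable plaques. Theorem~\ref{thm:criterion} asks about the exponents of the volume only. We know of no earlier result giving a rate of mixing, or a central limit theorem, on a dense subset of $\mathcal P$ for general $M$. In case (b), ergodicity is due to Burns, Dolgopyat and Pesin \cite{BDP}.

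Several ideas below are borrowed. The sets used in Section~\ref{s:gibbs} are a version of the juliennes of \cite{PuSh,BW}. Lemma~\ref{lem:LD} is a form of the large deviation bounds in \cite{D04,CYZ}. Product structure at exponentially small scales is used in \cite{DKRH} to go from exponential mixing to the Bernoulli property. Operator renewal equations entered the study of mixing rates in \cite{Sarig}, and the cumulant argument of Section~\ref{s:sde} follows \cite{BG}. The density of our hypotheses is quoted from \cite{ACW,Avila,DW}.

\subsection{Outline of the article}

The difficulty is that $f$ may have Gibbs $u$-states other than $\mu$, with center exponents of the wrong sign. We therefore cannot work one unstable plaque at a time, and we use both directions of time instead.

A correlation is the inner product of a function of the past with a function of the future. The first is nearly constant along $W^u$ and the second along $W^s$. We show that $\mu$ is the only Gibbs state for both foliations. It follows that an atypical orbit segment carries exponentially little $L^2$ mass for at least one of the two functions. On typical segments, Pesin theory lets us discard the high frequencies. Since the errors are measured in $L^2$, this step can be repeated, and it leads to a renewal equation with an exponentially decaying kernel.

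Section~\ref{s:abstract} states an abstract mixing theorem and deduces the results above. Section~\ref{s:gibbs} proves the uniqueness of $\mu$. Sections~\ref{s:LD}--\ref{s:renewal} prove the abstract theorem, and Section~\ref{s:sde} passes from mixing to homogenization.

\subsection{Notation}

Let $q=\dim M$, $q_s=\dim E^s$ and $q_u=\dim E^u$. A \emph{plaque} is a disc of diameter at most one in a leaf, and $\vol$ is leaf volume. We write $S_n\psi=\sum_{i<n}\psi\circ f^i$ and $U\psi=\psi\circ f^{-1}$, so $U$ is unitary for the inner product $\langle\cdot,\cdot\rangle$ of $L^2(\mu)$. The $C^\kappa$ norm is the sum of the supremum and the H\"older seminorm. The constants $C,c>0$ may change from line to line, and $A\lesssim B$ means $A\le CB$. In Sections~\ref{s:abstract}--\ref{s:renewal} the letter $x$ denotes a point of $M$.

\section{The abstract mixing result}\label{s:abstract}

From now on $f$ is a $\mu$-preserving partially hyperbolic $C^2$ diffeomorphism. A \emph{Gibbs $u$-state} is an invariant probability measure whose conditional measures on unstable plaques are absolutely continuous. Let $\cU(f)$ be the set of these measures, and let $\cS(f)=\cU(f^{-1})$. We use the following standard facts; see \cite{PeSi} and \cite[Section 11.2]{BDV}. The set $\cU(f)$ is compact and convex. It contains $\mu$, and it contains almost every ergodic component of each of its elements. In a foliation box, the conditional densities of its elements are bounded away from zero and infinity.

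\begin{ass}\label{ass:hyp}
The map $f$ is hyperbolic on average.
\end{ass}

\begin{ass}\label{ass:unique}
The measure $\mu$ is mixing, and $\cU(f^N)\cap\cS(f^N)=\{\mu\}$ for all $N\ge1$.
\end{ass}

Fix $\kappa\in(0,1)$. For a Borel function $\Psi$, let $\|\Psi\|_\fut$ be the least $L$ such that
\[
|\Psi(x)|\le L,\qquad|\Psi(x)-\Psi(y)|\le L\sup_{i\ge0}\dist(f^ix,f^iy)^\kappa\qquad(x,y\in M).
\]
Define $\|\Phi\|_\past$ in the same way using $f^{-1}$.

\begin{thm}\label{thm:abstract}
Under Assumptions~\ref{ass:hyp} and~\ref{ass:unique}, there are $C,c>0$ such that
\[
|\operatorname{Cov}_\mu(\Phi,\Psi\circ f^n)|\le Ce^{-cn}\|\Phi\|_\past\|\Psi\|_\fut\qquad\text{for all }n\ge0 .
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Assumption~\ref{ass:unique} holds by Proposition~\ref{prop:unique} below. In case (b), reverse time if necessary so that the center exponents are negative. By ergodicity they are negative almost everywhere. The subadditive ergodic theorem then gives \eqref{e:hyp} for large $N$, with $E^-=E^s\oplus E^c$ and $E^+=E^u$. So Theorem~\ref{thm:abstract} applies in both cases.

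Put $\Phi=\prod_{i<l}\psi_i\circ f^{n_i-n_{l-1}}$ and $\Psi=\prod_{i\ge l}\psi_i\circ f^{n_i-n_l}$. Then $\|\Phi\|_\past\|\Psi\|_\fut\le\prod_i\|\psi_i\|_{C^\kappa}$, which gives (i). Section~\ref{s:sde} derives (ii) and (iii) from (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Avila, Crovisier and Wilkinson \cite{ACW} prove the following dichotomy for a $C^1$ generic volume preserving diffeomorphism. Either all Lyapunov exponents vanish almost everywhere, or $\mu$ is ergodic with no zero exponent and its stable and unstable Oseledets spaces extend to a dominated splitting of $TM$. Partial hyperbolicity excludes the first alternative, and the second implies \eqref{e:hyp} for large $N$.

Dominated splittings persist and vary continuously, so \eqref{e:hyp} is a $C^1$ open condition. Smooth volume preserving diffeomorphisms are dense among $C^1$ ones \cite{Avila}, and center bunching is $C^1$ open. Hence \eqref{e:hyp} holds on an open and dense subset of $\mathcal P$. By \cite{DW}, accessibility holds on a $C^1$ open and dense set of volume preserving partially hyperbolic $C^2$ diffeomorphisms. Let $\mathcal O$ be the intersection of these two sets, and apply Theorem~\ref{thm:criterion}(a).
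\end{proof}

\section{Gibbs states for both foliations}\label{s:gibbs}

\begin{prop}\label{prop:unique}
Let $f$ be accessible. Suppose that $f$ is center bunched, or that its center exponents are all negative on a set of positive volume. Then Assumption~\ref{ass:unique} holds.
\end{prop}

The hypotheses pass to iterates of $f$, so it is enough to prove uniqueness for $N=1$.

\subsection{Negative center exponents}

By \cite{BDP}, accessibility and negative center exponents on a set of positive volume imply ergodicity. Thus $\mu$ is a hyperbolic measure that is ergodic for every iterate. By Pesin's spectral decomposition \cite{BP} it is mixing.

Let $\nu\in\cU(f)\cap\cS(f)$. We may assume that $\nu$ is ergodic. Its support is a union of leaves of $W^u$ and also of $W^s$, so by accessibility it equals $M$. Some unstable plaque $W_0$ contains a set of positive leaf volume consisting of $\mu$-generic points in one Pesin block. The local stable manifolds of these points have uniform size and are tangent to $E^s\oplus E^c$. By their absolute continuity, every unstable plaque close to $W_0$ meets the basin of $\mu$ in positive leaf volume. Since $\nu$ has full support, it gives positive mass to this basin. Hence $\nu=\mu$.

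\subsection{The center bunched case}

Here $\mu$ is mixing, because an accessible element of $\mathcal P$ has the K-property \cite{BW}. Choose continuous positive functions $\lambda,\gamma,\hat\gamma$ with
\begin{gather*}
\|Df|E^s\|<\lambda<\gamma<\co(Df|E^c)\le\|Df|E^c\|<\hat\gamma<\co(Df|E^u),\\
\lambda<1,\qquad\lambda\hat\gamma<\gamma .
\end{gather*}
Fix a small $\delta_0>0$, a point $x$, and $y\in W^s(x)$ at leaf distance at most $\delta_0$ from $x$. The inequalities above remain true, with a uniform margin, when $Df$ is evaluated within distance $O(\delta_0)$ of the point at which $\lambda,\gamma,\hat\gamma$ are evaluated. Write $\lambda_n=\prod_{i<n}\lambda(f^ix)$, and define $\gamma_n,\hat\gamma_n$ likewise.

For small $r>0$, let $N$ be the first integer with $\lambda_N\le r\gamma_N$. Then $N\to\infty$ as $r\to0$, and $r\lesssim\lambda_N/\gamma_N$. Consequently there is $c_0>0$ with
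\begin{equation}\label{e:small}
r\hat\gamma_n\lesssim\frac{\lambda_n\hat\gamma_n}{\gamma_n}\prod_{i=n}^{N-1}\frac{\lambda(f^ix)}{\gamma(f^ix)}\le e^{-c_0N}\qquad(0\le n\le N).
\end{equation}
For $p\in\{x,y\}$ and $A\ge1$, define
\[
K(p,A)=\{z:\dist(f^nz,f^np)\le Ar\hat\gamma_n\text{ for }0\le n\le N\},\qquad
V=\frac{(r\hat\gamma_N)^{q_u}}{|\det Df^N|E^u(x)|}.
\]
In the next lemma, plaques are taken in small foliation boxes containing $x$ and $y$.

\begin{lemma}\label{lem:jul}
For every $A\ge1$ there is $A'$ such that the following hold for small $r$ and $p\in\{x,y\}$.
\begin{itemize}
\item[(a)] An unstable plaque $W$ that meets $B(p,Ar)$ satisfies
\[
\vol(W\cap K(p,A))\le A'V,\qquad\vol(W\cap K(p,A'))\ge V/A'.
\]
\item[(b)] A stable plaque that meets $K(x,A)$ contains a disc of radius $r$ lying in $K(y,A')$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Use exponential coordinates along the orbit of $p$, and measure a vector by the largest of its three components. The map becomes $f_n=L_n+g_n$, where $L_n=Df(f^np)$. The maps $g_n$ have bounded $C^2$ norms and vanish at $0$ together with their derivatives. Put $\eta=e^{-c_0N/2}$ and cut $g_n$ off outside the ball of radius $\eta$, so that $\|Dg_n\|\lesssim\eta$ everywhere. By \eqref{e:small}, this does not alter the orbits in $K(p,A)$ or $K(p,A')$.

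Extend $W$ to a graph of slope at most one over all of $E^u(p)$. Its successive images are again such graphs. Let $h_n$ be the height of the $n$th graph over the origin. Then $h_{n+1}\le\hat\gamma(f^nx)h_n$, so $h_n\lesssim Ar\hat\gamma_n$. Let $u_n$ be the $E^u$ coordinate of an orbit on these graphs. The map $u_n\mapsto u_{n+1}$ is a diffeomorphism with derivative $L_n|E^u+O(\eta)$. Since $N\eta\to0$, the Jacobian of $u_0\mapsto u_N$ is comparable to $|\det Df^N|E^u(p)|$. These determinants for $p=x$ and $p=y$ are comparable, because $E^u$ is H\"older and the two orbits approach each other exponentially.

Points of $K(p,A)$ have $|u_N|\lesssim Ar\hat\gamma_N$, which gives the upper bound. For the lower bound, note that
\[
|u_n|/\hat\gamma_n\le(1-c)|u_{n+1}|/\hat\gamma_{n+1}+C\eta Ar .
\]
So $|u_N|\le r\hat\gamma_N$ implies $|u_n|+h_n\lesssim Ar\hat\gamma_n$ for all $n\le N$. All such orbits start in $W\cap K(p,A')$.

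(b) Now use exponential coordinates along the orbit of $x$, without the cutoff. Let $z\in K(x,A)$, and let $z'$ be the point of its stable plaque with the same $E^s$ coordinate as $y$. Denote the three orbits in coordinates by $y_n,z_n,z'_n$. For $n\le N$,
\[
|y_n|+|z_n'-z_n|\lesssim\delta_0\lambda_n,\qquad|z_n|\lesssim Ar\hat\gamma_n .
\]
Consider the second difference $D_n=z_n'-y_n-z_n$. As $f_n$ is $C^2$ and fixes the origin,
\[
f_n(y_n+z_n)-f_n(y_n)-f_n(z_n)=O(|y_n||z_n|).
\]
By bunching, $|y_n||z_n|\lesssim Ar\gamma_n$. Therefore
\[
D_{n+1}=L_nD_n+O(\delta_0|D_n|+Ar\gamma_n),\qquad|D_0^s|\lesssim Ar,\qquad|D_N|\lesssim\lambda_N\le r\gamma_N .
\]
Put $Z=\max_{n\le N}|D_n|/\gamma_n$. We estimate the $E^s$ component forwards in time and the $E^c\oplus E^u$ component backwards:
\begin{align*}
|D^s_{n+1}|/\gamma_{n+1}&\le(1-c)|D^s_n|/\gamma_n+C(\delta_0Z+Ar),\\
|D^{cu}_n|/\gamma_n&\le(1-c)|D^{cu}_{n+1}|/\gamma_{n+1}+C(\delta_0Z+Ar).
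\end{align*}
Thus $Z\le C(\delta_0Z+Ar)$ with $C$ independent of $A$ and $\delta_0$. For small $\delta_0$ this gives $Z\lesssim Ar$, and so $|z'_n-y_n|\lesssim Ar\hat\gamma_n$. The $n$th image of the stable disc of radius $r$ about $z'$ has radius at most $r\lambda_n\le r\hat\gamma_n$. Hence the disc lies in $K(y,A')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unique} in the center bunched case]
Let $\nu\in\cU(f)\cap\cS(f)$. For suitable constants $A_1,A_2$ and all small $r$,
\[
\nu(B(x,r))\lesssim\frac{r^{q_u}}V\,\nu(K(x,A_1))\lesssim\frac{r^{q_u}}V\,\nu(K(y,A_2))\lesssim\nu(B(y,2A_2r)).
\]
The first and third inequalities follow from Lemma~\ref{lem:jul}(a) by disintegrating $\nu$ on unstable plaques. For the second, disintegrate on stable plaques. A plaque that meets $K(x,A_1)$ does so in volume $O(r^{q_s})$, and by Lemma~\ref{lem:jul}(b) it meets $K(y,A_2)$ in volume at least $cr^{q_s}$.

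So if the upper density $\limsup_{r\to0}r^{-q}\nu(B(\cdot,r))$ is finite at $y$, it is finite at $x$. The same argument for $f^{-1}$ applies along unstable leaves. The upper density is finite at $\mu$-almost every point, so by accessibility it is finite everywhere. This implies $\nu\ll\mu$, and ergodicity gives $\nu=\mu$.
\end{proof}

\section{Large deviations in both directions of time}\label{s:LD}

We begin the proof of Theorem~\ref{thm:abstract}. Passing to an iterate changes the norms $\|\cdot\|_\past$ and $\|\cdot\|_\fut$ only by constant factors, and $\|\Psi\circ f\|_\fut\le\|\Psi\|_\fut$. So we may assume that \eqref{e:hyp} holds with $N=1$. Write $\cU=\cU(f)$ and $\cS=\cS(f)$.

\begin{lemma}\label{lem:LD}
There is a $C^2$ neighbourhood $\cT$ of the identity in $\operatorname{Diff}^2(M)$ with the following property. If $\chi$ is continuous and $\int\chi\,d\nu>0$ for all $\nu\in\cU$, then there are $C,c>0$ such that
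\[
\vol\{x\in W:S_n\chi(Tx)\le0\}\le Ce^{-cn}
\]
for all unstable plaques $W$, all $T\in\cT$ and all $n\ge1$.
\end{lemma}

\begin{proof}
After decreasing $\chi$ slightly, we may assume that it is Lipschitz. Fix a narrow invariant cone field about $E^u$. Call a probability measure \emph{standard} if it has the form $e^\omega\vol_{W'}$, where $\Lip\omega\le A_2$ and $W'$ is a complete immersed $C^2$ submanifold of dimension $q_u$, tangent to the cone field, with second fundamental form bounded by $A_1$. Take $A_1$ large and then $A_2$ large. By the usual curvature and distortion estimates, for all large $n$ the map $f^n$ sends each such measure to a standard one, even if only $\Lip\omega\le2A_2$.

Let $\nu_n$ be any sequence of standard measures. The measure $f^i_*\nu_n$ has a uniformly log-Lipschitz density on a submanifold whose unit discs approach unstable plaques as $i\to\infty$, uniformly in $n$. Hence every limit point of $n^{-1}\sum_{i<n}f^i_*\nu_n$ belongs to $\cU$; this is the construction of \cite{PeSi}. By compactness there is a large $n_0$ such that $\int S_{n_0}\chi\,d\nu\ge1$ for every standard $\nu$.

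For a sufficiently small $t>0$, every standard $\nu$ therefore satisfies
\[
Z:=\int e^{-tS_{n_0}\chi}\,d\nu\le1-t/2,
\]
and $f_*^{n_0}(Z^{-1}e^{-tS_{n_0}\chi}\nu)$ is again standard. By induction, $\int e^{-tS_{pn_0}\chi}\,d\nu\le(1-t/2)^p$ for all $p$. It follows that $\nu\{S_n\chi\le0\}\le Ce^{-cn}$.

Finally, let $x\in W$ and $W'=T(W^u(x))$. If $\cT$ is small, $W'$ is a submanifold of the kind above. Its balls grow at a bounded exponential rate. So for large $A_2$, the function $e^{-A_2\dist_{W'}(Tx,\cdot)}$ has bounded integral, and normalizing it gives a standard measure whose density on $TW$ is bounded below.
\end{proof}

We shrink $\cT$ so that it is closed under inversion and serves for $f^{-1}$ as well. The next lemma is the only place where uniqueness in Assumption~\ref{ass:unique} is used.

\begin{lemma}\label{lem:split}
Every continuous $\psi$ with $\int\psi\,d\mu>0$ is a sum $\chi+\chi'$ of continuous functions such that $\int\chi\,d\nu>0$ for all $\nu\in\cU$ and $\int\chi'\,d\nu'>0$ for all $\nu'\in\cS$.
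\end{lemma}

\begin{proof}
The set $\{(\nu-\nu',\int\psi\,d\nu'):\nu\in\cU,\ \nu'\in\cS\}$ is convex and weak-$*$ compact in $C(M)^*\times\R$. Since $\cU\cap\cS=\{\mu\}$, it is disjoint from the closed convex set $\{0\}\times(-\infty,0]$. The Hahn--Banach theorem gives $\chi\in C(M)$, $t\in\R$ and $\eta>0$ with
\[
\int\chi\,d(\nu-\nu')+t\int\psi\,d\nu'\ge\eta\qquad(\nu\in\cU,\ \nu'\in\cS).
\]
Taking $\nu=\nu'=\mu$ shows that $t>0$, and we normalize $t=1$. Then
\[
\min_{\nu\in\cU}\int\chi\,d\nu+\min_{\nu'\in\cS}\int(\psi-\chi)\,d\nu'>0 .
\]
Adding a constant to $\chi$ makes both minima positive.
\end{proof}

Put $\ell^-=\log\|Df|E^-\|$ and $\ell^+=\log\|Df^{-1}|E^+\|$. Choose $\beta>0$ such that $\int\ell^\pm\,d\mu<-2\beta$ and such that $\|Df|E^s\|$ and $\|Df^{-1}|E^u\|$ are at most $e^{-\beta}$. Define the good sets
\begin{align*}
G_k^-&=\Big\{x:\sum_{l<i}\ell^-(f^lx)\le-2\beta i\ \text{ for all }i\ge k\Big\},\\
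G_k^+&=\Big\{x:\sum_{l<i}\ell^+(f^{-l}x)\le-2\beta i\ \text{ for all }i\ge k\Big\}.
\end{align*}
We also need norms that reduce to the $L^2$ norm on functions of the distant past or future. Let $\delta\in(0,\kappa\beta/2]$ be a constant, to be fixed in the next proof. Let $\|\Psi\|_{\fut,n}$ be the least $L$ such that
\[
\|\Psi\|_2\le L,\qquad|\Psi(x)|\le Le^{\delta n},\qquad|\Psi(x)-\Psi(y)|\le Le^{\delta n}\sup_{i\ge n}\dist(f^ix,f^iy)^\kappa
\]
for all $x,y$. Define $\|\Phi\|_{\past,m}$ in the same way using $f^{-1}$.

\begin{lemma}\label{lem:bad}
Suppose that $\|\Phi\|_{\past,m}\le1$ and $\|\Psi\|_{\fut,n}\le1$ for some $m,n\ge0$, and put
\[
H(z,z')=|\Phi(z)\Psi(z')|\big(1_{M\setminus G_k^+}(z)+1_{M\setminus G_k^-}(z')\big).
\]
Then $\int H(z,Tz)\,d\mu(z)\le Ce^{-ck}$ for all $T\in\cT$ and $k\ge1$. The constants depend only on $f$ and $\kappa$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the term involving $G_k^-$. Write $-\ell^--2\beta=\chi+\chi'$ as in Lemma~\ref{lem:split}. Then
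\[
M\setminus G_k^-\subset\bigcup_{i\ge k}(B_i\cup B_i'),\qquad B_i=\{S_i\chi\le0\},\quad B_i'=\{S_i\chi'\le0\}.
\]
By the Cauchy--Schwarz inequality, the integral in question is at most
\begin{equation}\label{e:CS}
C\sum_{i\ge k}\big(\|\Phi1_{T^{-1}B_i}\|_2+\|\Psi1_{B_i'}\|_2\big).
\end{equation}
Apply Lemma~\ref{lem:LD} to $f$ and to $f^{-1}$. It gives $c_1>0$ such that $T^{-1}B_i$ meets each unstable plaque, and $f^iB'_i$ meets each stable plaque, in volume at most $Ce^{-c_1i}$. We fix $\delta=\min\{\kappa\beta/2,c_1/8\}$.

Suppose that a set $B$ meets each plaque of one foliation in volume at most $\eta$, and that a function $h$ oscillates by at most one on these plaques. Disintegrating $\mu$ in finitely many foliation boxes gives
\begin{equation}\label{e:plaque}
\int_Bh^2\,d\mu\lesssim\eta\,(1+\|h\|_2^2).
\end{equation}
The oscillation of $\Phi$ on unstable plaques is at most $e^{(\delta-\kappa\beta)m}\le1$. So $\|\Phi1_{T^{-1}B_i}\|_2^2\lesssim e^{-c_1i}$.

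For $i\le n/2$, the oscillation of $\Psi\circ f^{-i}$ on stable plaques is at most $e^{\delta n-\kappa\beta n/2}\le1$. By \eqref{e:plaque} and invariance of $\mu$, we get $\|\Psi1_{B'_i}\|_2^2\lesssim e^{-c_1i}$. For $i>n/2$, we use the supremum of $\Psi$ instead:
\[
\|\Psi1_{B_i'}\|_2^2\le e^{2\delta n}\mu(f^iB_i')\lesssim e^{-c_1i/2}.
\]
Substituting these bounds into \eqref{e:CS} proves the lemma.
\end{proof}

\section{Removing the high frequencies}\label{s:product}

Let $\Delta$ be the weighted Laplacian that is self-adjoint on $L^2(\mu)$. Put $\Lambda=(1-\Delta)^{1/2}$ and $\|h\|_{H^s}=\|\Lambda^sh\|_2$. Let $\Pi_j$ be the spectral projection of $\Lambda$ for the interval $[0,e^j]$. It has finite rank. The main estimate of the article says that the past and the future interact only through low frequencies.

\begin{prop}\label{prop:key}
There are $\alpha\in(0,1]$, $C>0$ and self-adjoint operators $Q_j=\Pi_jQ_j\Pi_j$, uniformly bounded on $L^2$, such that
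\[
|\langle\Phi-Q_j\Phi,\Psi\rangle|\le Ce^{-\alpha j}\|\Phi\|_{\past,m}\|\Psi\|_{\fut,n}\qquad\text{whenever }m,n\ge j\ge1 .
\]
\end{prop}

\begin{proof}
We may assume that $j$ is large and that both norms are at most one. Since $f$ is $C^2$, the dominated bundles $E^\pm$ are $\theta$-H\"older for some $\theta\in(0,1]$. Put $r=e^{-j/(8q)}$.

\medskip\noindent\emph{Step 1: the operator.}
For $x\in M$, use exponential coordinates $(u,w)\in E^+(x)\times E^-(x)$ and let $D_x=\{|u|\le r,\ |w|\le r\}$. Write $\av_xh$ for the $\mu$-average of $h$ over $D_x$, and put $Ph(x)=\av_xh$. The operator $P$ is bounded on $L^2$ uniformly in $r$. The set $\{x:z\in D_x\}$ lies between the dilates of $D_z$ by the factors $1\pm Cr^\theta$. Hence $P^*1=1+O(r^\theta)$, and
\begin{equation}\label{e:avg}
\langle\Phi,\Psi\rangle-\langle P\Phi,P\Psi\rangle=\int\big(\av_x(\Phi\Psi)-\av_x\Phi\,\av_x\Psi\big)\,d\mu(x)+O(r^\theta).
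\end{equation}
The functions $1_{D_x}$ are bounded in $H^{1/4}$, so $\|P^*\|_{L^2\to H^{1/4}}\lesssim r^{-q}$. It follows that $\|P(1-\Pi_j)\|_{L^2\to L^2}\lesssim e^{-j/8}$. We set $Q_j=\Pi_jP^*P\Pi_j$. It remains to show that the integral in \eqref{e:avg} is exponentially small in $j$.

\medskip\noindent\emph{Step 2: stable and unstable discs.}
There is a constant $C_0>0$ such that $S_i\ell^-\le C_0k-2\beta i$ on $G_k^-$ for all $i\ge0$. Let $k$ be the largest integer with $e^{C_0k}\le r^{-1/2}$. Then $k\ge cj$.

The plaque family theorem \cite[Theorem 5.5]{HPS} gives a continuous, locally invariant family of $C^1$ discs, the disc centred at $z$ being tangent to $E^-(z)$ there. On a subdisc of fixed radius, the derivative of $f$ along the disc has norm at most $e^{\ell^-(z)+\beta}$. By induction on $i$, each $z\in G_k^-$ is the centre of a disc of radius $cr^{1/2}$ on which $f^i$ has Lipschitz constant at most
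\begin{equation}\label{e:contract}
r^{-1/2}e^{-\beta i}\qquad(i\ge0).
\end{equation}
All forward images of its tangent spaces stay close to $E^-$, so by domination the disc is everywhere tangent to $E^-$.

The measure $\mu$ is ergodic, so by \eqref{e:hyp} it is hyperbolic with stable Oseledets space $E^-$. After a null set is removed from $G_k^-$, our discs are therefore pieces of Pesin stable manifolds. By Pesin's absolute continuity theorem \cite[Section 8.6]{BP}, their holonomy $z\mapsto z'$ between transversals $\Sigma,\Sigma'$ has Jacobian
\[
\prod_{i\ge0}\frac{|\det Df|T_{f^iz}f^i\Sigma|}{|\det Df|T_{f^iz'}f^i\Sigma'|}.
\]
Suppose that $\dist(z,z')\lesssim r$ and that both transversals make an angle $O(r^\theta)$ with $E^+$. After $i$ iterates the angle is $O(2^{-i}r^\theta)$ by domination, and the distance is $O(r^{1/2}e^{-\beta i})$ by \eqref{e:contract}. So the Jacobian is $1+O(r^{\theta/2})$. The same statements, with time reversed, hold for unstable discs through points of $G_k^+$.

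\medskip\noindent\emph{Step 3: independence in a box.}
Fix $x$. Each stable disc through a point of $D_x\cap G_k^-$ contains a graph over $\{|w|\le3r\}$ of slope $O(r^\theta)$. Distinct graphs are disjoint. Let $\Gamma^-$ be their union, and label each graph by its point $(u_0,0)$. Define $\Gamma^+$ in the same way from $D_x\cap G_k^+$, with labels $(0,w_0)$. Each graph of one family meets each graph of the other exactly once. Consider the maps that send $z=(u,w)$ to
\[
(u_0,w)\ \text{ on }\Gamma^-,\qquad(u,w_0)\ \text{ on }\Gamma^+,\qquad(u_0,w_0)\ \text{ on }\Gamma^-\cap\Gamma^+ .
\]
Each is a bijection onto a product set and moves points by $O(r^{1+\theta})$. Each has Jacobian $1+O(r^{\theta/2})$. For the first two maps this follows from Fubini's theorem and Step 2, applied to coordinate slices. For the third, compose the second with the stable holonomy from each unstable graph to $\{w=0\}$.

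Let $\psi(u_0)=\Psi(u_0,0)$ when $u_0$ is a label, and $\psi=0$ otherwise. Define $\varphi(w_0)$ from $\Phi$ similarly. Let $\bar\psi,\bar\varphi$ be their Lebesgue averages over the balls of radius $r$. By \eqref{e:contract}, the oscillation of $\Psi$ on a stable graph is $O(e^{(\delta-\kappa\beta)n})=O(e^{-\kappa\beta j/2})$. The same holds for $\Phi$ on an unstable graph. Put
\[
\eta=r^{\theta/2}+e^{-\kappa\beta j/2},\qquad A_h(x)=\Big(1+r^{-q}\int_{B(x,10r)}h^2\,d\mu\Big)^{1/2}.
\]
The root mean squares of $\varphi$ and $\psi$ on the balls of radius $2r$ are $O(A_\Phi)$ and $O(A_\Psi)$. The three changes of variables now give
\begin{gather*}
\av_x(\Phi1_{\Gamma^+})=\bar\varphi+O(\eta A_\Phi),\qquad\av_x(\Psi1_{\Gamma^-})=\bar\psi+O(\eta A_\Psi),\\
\av_x(\Phi\Psi1_{\Gamma^+\cap\Gamma^-})=\bar\varphi\,\bar\psi+O(\eta A_\Phi A_\Psi).
\end{gather*}
Here we used that the density of $\mu$ is constant up to a factor $1+O(r)$. Also, the domain of integration changes only within a boundary layer of relative volume $O(r^\theta)$, whose contribution is bounded by the Cauchy--Schwarz inequality.

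\medskip\noindent\emph{Step 4: the remaining points.}
Since $\Gamma^\pm\supset D_x\cap G_k^\pm$, Step 3 bounds the integrand in \eqref{e:avg} by a constant times
\[
\eta A_\Phi(x)A_\Psi(x)+r^{-q}\int_{D_x}H(z,z)\,d\mu(z)+r^{-2q}\int_{D_x}\int_{D_x}H(z,z')\,d\mu(z)\,d\mu(z'),
\]
with $H$ as in Lemma~\ref{lem:bad}. The functions $A_\Phi,A_\Psi$ are bounded in $L^2$. Integrating over $x$, we obtain a constant times
\[
\eta+\int H(z,z)\,d\mu(z)+r^{-q}\iint_{\dist(z,z')\le4r}H(z,z')\,d\mu(z)\,d\mu(z').
\]
In the last term, use finitely many charts and write $z'=z+v$ with $|v|\lesssim r$. Each translation by such a $v$ extends, by means of a fixed cutoff, to an element of $\cT$. So Lemma~\ref{lem:bad} bounds both integral terms by $Ce^{-ck}$. Since $k\ge cj$, the proposition follows.
\end{proof}

\section{The renewal equation}\label{s:renewal}

Fix an integer $K\ge\max\{1,2(q+1)/\delta\}$. If $h=\Pi_{2j}h$, the Sobolev inequality gives $\|h\|_{C^1}\lesssim e^{2(q+1)j}\|h\|_2$. Therefore
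\begin{equation}\label{e:band}
\|U^nh\|_{\past,n}+\|U^{-n}h\|_{\fut,n}\lesssim\|h\|_2\qquad\text{if }h=\Pi_{2j}h\text{ and }n\ge Kj .
\end{equation}
The constant does not depend on $j$. This allows us to apply Proposition~\ref{prop:key} to its own output.

\begin{prop}\label{prop:decay}
There are $s,c,C>0$ such that $\|U^nh\|_{H^{-s}}\le Ce^{-cn}\|h\|_{C^1}$ for all $n\ge0$ and all $h\in C^1(M)$ of mean zero.
\end{prop}

\begin{proof}
Let $\|h\|_{C^1}\le1$, and put $h_n=U^nh$.

\medskip\noindent\emph{Step 1: error operators.}
Define $E_j=\Pi_{2j}U^{Kj}(1-Q_j)$. These operators are uniformly bounded on $L^2$, and
\begin{equation}\label{e:onestep}
\Pi_{2j}h_n=\Pi_{2j}U^{Kj}Q_jh_{n-Kj}+E_jh_{n-Kj}.
\end{equation}
Apply Proposition~\ref{prop:key} with $\Psi=U^{-Kj}\Pi_{2j}g$ for $g\in L^2$, and use \eqref{e:band}. This gives
\begin{equation}\label{e:E}
\|E_jh_m\|_2\lesssim e^{-\alpha j}\quad(m\ge j),\qquad\|E_jU^{Kl}Q_l\|_{L^2\to L^2}\lesssim e^{-\alpha j}\quad(l\ge j).
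\end{equation}
Since $U$ is bounded on $H^{-1}$, there is an integer $L\ge2$ with $\|\Pi_{2j}U^{Kj}\|_{H^{-1}\to L^2}\le e^{(L-1)j}$. Put
\[
s=\frac\alpha{2L},\qquad\omega=\frac s{12K}.
\]
With $l=Lj$, define
\[
X_j=E_j(1-\Pi_{2l})=\Pi_{2j}U^{Kj}(1-\Pi_{2l}),\qquad Y_j=E_j\Pi_{2l}U^{Kl}Q_l=(E_j-X_j)U^{Kl}Q_l\Pi_l .
\]
We have $\|1-\Pi_{2l}\|_{H^{-s}\to H^{-1}}\le e^{-l}$ and $\|\Pi_l\|_{H^{-s}\to L^2}\le e^{\alpha j/2}$. Together with \eqref{e:E}, these give
\begin{equation}\label{e:XY}
\|X_j\|_{H^{-s}\to L^2}\le e^{-j},\qquad\|Y_j\|_{H^{-s}\to L^2}\lesssim e^{-\alpha j/2}.
\end{equation}
Applying \eqref{e:onestep} at level $l$ yields the identity
\[
E_jh_m=X_jh_m+Y_jh_{m-Kl}+E_jE_lh_{m-Kl}.
\]

\medskip\noindent\emph{Step 2: iteration.}
Put $j_p=L^pj$ and $t_p=K(j_0+\dots+j_p)$, so that $t_p\le2Kj_p$. Substituting the last identity repeatedly into \eqref{e:onestep}, we find for every $p_*\ge0$ that
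\begin{equation}\label{e:expand}
\begin{split}
\Pi_{2j}h_n={}&\Pi_{2j}U^{Kj}Q_jh_{n-t_0}+\sum_{p<p_*}E_{j_0}\cdots E_{j_{p-1}}\big(X_{j_p}h_{n-t_p}+Y_{j_p}h_{n-t_{p+1}}\big)\\
&+E_{j_0}\cdots E_{j_{p_*}}h_{n-t_{p_*}} .
\end{split}
\end{equation}
Let $R_{j,i}$ be the operator that multiplies $h_{n-i}$ in the first line when the sum runs over all $p\ge0$. It does not depend on $n$ or $h$. By \eqref{e:XY} and the choice of $\omega$,
\begin{equation}\label{e:R}
\sum_{i\ge1}e^{\omega i}\|R_{j,i}\|_{H^{-s}\to L^2}\lesssim e^{sj+K\omega j}+\sum_{p\ge0}C^pe^{-\alpha j_p/4}\lesssim e^{5sj/4}.
\end{equation}
We claim that
\begin{equation}\label{e:rem}
\Big\|\Pi_{2j}h_n-\sum_{i=1}^nR_{j,i}h_{n-i}\Big\|_2\lesssim e^{3sj/2-\omega n}.
\end{equation}
If $n<3Kj$, then $\omega n\le sj/4$, and the claim follows from \eqref{e:R} and $\|h_m\|_2\le1$. Otherwise take $p_*$ maximal with $3Kj_{p_*}\le n$. Then $n-t_{p_*}\ge j_{p_*}$, so \eqref{e:E} applies to the last term of \eqref{e:expand}. The left side of \eqref{e:rem} involves only this term and terms of the series with $p\ge p_*$. It is therefore at most a constant times
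\[
\sum_{p\ge p_*}C^pe^{-\alpha j_p/2}\lesssim e^{-\alpha j_{p_*}/4}\le e^{-\alpha n/(12KL)}\le e^{-\omega n}.
\]
This proves the claim.

\medskip\noindent\emph{Step 3: summing over frequencies.}
For a large integer $j_*$, put
\[
R_i=\sum_{j>j_*}(\Pi_{2j}-\Pi_{2j-2})R_{j,i},\qquad F=\Pi_{2j_*}U .
\]
We have $\|\Pi_{2j}-\Pi_{2j-2}\|_{L^2\to H^{-s}}\lesssim e^{-2sj}$. By \eqref{e:R}, we can fix $j_*$ so that
\[
\sum_{i\ge1}e^{\omega i}\|R_i\|_{H^{-s}\to H^{-s}}\le\tfrac12 .
\]
Summing \eqref{e:rem} over the frequency bands gives the renewal equation
\[
h_n=Fh_{n-1}+\sum_{i=1}^nR_ih_{n-i}+g_n\quad(n\ge1),\qquad\|g_n\|_{H^{-s}}\lesssim e^{-\omega n}.
\]
Put $g_0=h$, and form the generating functions $\hat h(\zeta)=\sum_{n\ge0}\zeta^nh_n$, $\hat g(\zeta)$ and $\hat R(\zeta)$. For $|\zeta|<1$ they satisfy, in the complexification of $H^{-s}$,
\[
\big(1-\hat R(\zeta)-\zeta F\big)\hat h(\zeta)=\hat g(\zeta).
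\]
On the disc $|\zeta|<e^\omega$, the operator $1-\hat R(\zeta)$ is holomorphic and invertible. Also $F$ has finite rank, and $1-\hat R(\zeta)-\zeta F$ is the identity at $\zeta=0$. By the analytic Fredholm theorem, its inverse is meromorphic on this disc. Choose $\rho\in(1,e^\omega)$ such that the inverse has no pole in $1<|\zeta|\le\rho$. This choice is independent of $h$.

Since $\mu$ is mixing, $h_n\to0$ weakly in $L^2$, and hence in the norm of $H^{-s}$. So $(1-|\zeta|)\|\hat h(\zeta)\|_{H^{-s}}\to0$ as $|\zeta|\uparrow1$. The meromorphic continuation of $\hat h$ therefore has no pole on the unit circle. It is holomorphic in a neighbourhood of $|\zeta|\le\rho$, and on $|\zeta|=\rho$ it is bounded independently of $h$. Cauchy's estimate gives $\|h_n\|_{H^{-s}}\lesssim\rho^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Let $\|\Phi\|_\past\le1$ and $\|\Psi\|_\fut\le1$. Then $\|U^n\Phi\|_{\past,n}\le1$ and $\|U^{-n}\Psi\|_{\fut,n}\le1$ for every $n$. It is enough to consider large times of the form $3n$. Take $1\le j\le n/K$, and put $h=Q_jU^n\Phi$ and $h'=Q_jU^{-n}\Psi$. Two applications of Proposition~\ref{prop:key}, the second using \eqref{e:band}, give
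\begin{align*}
\langle\Phi,\Psi\circ f^{3n}\rangle=\langle U^n\Phi,U^{-2n}\Psi\rangle
&=\langle U^nh,U^{-n}\Psi\rangle+O(e^{-\alpha j})\\
&=\langle U^nh,h'\rangle+O(e^{-\alpha j}).
\end{align*}
The same proposition, with one function equal to $1$, shows that $h$ and $h'$ have the same means as $\Phi$ and $\Psi$ up to $O(e^{-\alpha j})$. Finally, $\|h\|_{C^1}\|h'\|_{H^s}\lesssim e^{(q+2)j}$. By Proposition~\ref{prop:decay},
\[
|\operatorname{Cov}_\mu(\Phi,\Psi\circ f^{3n})|\lesssim e^{-\alpha j}+e^{(q+2)j-cn}.
\]
Take $j$ to be the integer part of a sufficiently small fixed multiple of $n$.
\end{proof}

\section{Convergence to the diffusion}\label{s:sde}

It remains to deduce parts (ii) and (iii) of Theorem~\ref{thm:main} from part (i). The map $v\mapsto\tilde v$ is bounded from $C_0^\kappa(\Omega)$ to the mean zero functions in $C^\kappa(M)$, so (ii) is immediate. For $v\in C^\kappa_0(\Omega,\R^m)$, write
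\[
v_t=\int_0^tv\circ\phi_u\,du,\qquad I_t=\int_0^tv_u\otimes(v\circ\phi_u)\,du .
\]
We use the case $p=\infty$ of the abstract theorem of Kelly and Melbourne.

\begin{thm}[{\cite[Theorem 2.3]{KM17}}]\label{thm:KM}
Let $\auto$ be a bilinear form on $C_0^\kappa(\Omega)$. Suppose that the following hold for all $m$ and all $v\in C^\kappa_0(\Omega,\R^m)$.
\begin{itemize}
\item[(a)] The finite dimensional distributions of $(n^{-1/2}v_{nt},n^{-1}I_{nt})$ converge to those of $(W,\mathbb W)$, where $W$ is a Brownian motion and $\mathbb W^{ij}(t)=\int_0^tW^i\,dW^j+t\,\auto(v^i,v^j)$, with an It\^o integral.
\item[(b)] For every $p<\infty$, we have $\|v_t\|_p\lesssim t^{1/2}$ and $\|I_t\|_p\lesssim t$ for all $t\ge0$.
\end{itemize}
Then the convergence in Theorem~\ref{thm:main}(iii) holds.
\end{thm}

\subsection{Sums over the base}

Put
\[
V_n=\sum_{i<n}\tilde v\circ f^i,\qquad\VV_n=\sum_{i<j<n}(\tilde v\circ f^i)\otimes(\tilde v\circ f^j),\qquad\Theta=\sum_{n\ge1}\int\tilde v\otimes(\tilde v\circ f^n)\,d\mu .
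\]
Extend $V$ and $\VV$ to real times by linear interpolation.

\begin{lemma}\label{lem:base}
For every $p<\infty$,
\[
\big\|\max_{k\le n}|V_k|\big\|_p\lesssim n^{1/2},\qquad\big\|\max_{k\le n}|\VV_k|\big\|_p\lesssim n .
\]
The process $(n^{-1/2}V_{nt},n^{-1}\VV_{nt})$ converges weakly, in the locally uniform topology, to $(\widetilde W(t),\int_0^t\widetilde W\otimes d\widetilde W+t\Theta)$, where $\widetilde W$ is a Brownian motion.
\end{lemma}

\begin{proof}
Let $\psi_1,\dots,\psi_p$ be components of $\tilde v$. Split the times $n_1,\dots,n_p$ into two groups at their largest gap. By (i), every joint moment factorizes across this gap with an exponentially small error. A joint cumulant of two independent groups vanishes, so
\begin{equation}\label{e:cum}
|\operatorname{Cum}(\psi_1\circ f^{n_1},\dots,\psi_p\circ f^{n_p})|\lesssim e^{-c(\max n_i-\min n_i)/p}.
\end{equation}
Thus the sum of the absolute values of these cumulants over $0\le n_i<n$ is $O(n)$. Cumulants of order one vanish. Expanding moments in cumulants therefore gives
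\[
\sum_{0\le n_1,\dots,n_{2p}<n}\Big|\int\prod_{i=1}^{2p}\psi_i\circ f^{n_i}\,d\mu\Big|\lesssim n^p .
\]
Hence $\|V_n\|_p\lesssim n^{1/2}$ and $\|\VV_n\|_p\lesssim n$ for every $p$. For $k\le l\le n$ we have
\[
\VV_l-\VV_k=\VV_{l-k}\circ f^k+V_k\otimes(V_l-V_k),
\]
so $\|\VV_l-\VV_k\|_p\lesssim n^{1/2}(l-k)^{1/2}$. Kolmogorov's criterion now gives tightness and both maximal bounds.

By \eqref{e:cum}, the joint cumulants of $n^{-1/2}V_{nt}$ of order at least three tend to zero. The covariances converge to those of a Brownian motion $\widetilde W$ with covariance matrix $\int\tilde v\otimes\tilde v\,d\mu+\Theta+\Theta^T$. This proves convergence of the first component.

For the second, divide $[0,t]$ into $L$ equal intervals. In $n^{-1}\VV_{nt}$, the pairs $(i,j)$ with $i/n$ and $j/n$ in different intervals form a left-point Riemann sum. As $n\to\infty$ and then $L\to\infty$, this sum converges to $\int_0^t\widetilde W\otimes d\widetilde W$, jointly with the first component. The mean of the remaining part tends to $t\Theta$ as $n\to\infty$.

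That remaining part involves $O(n^2/L)$ pairs. The covariance of two of its terms is the sum of a fourth cumulant and two products of pair covariances. By \eqref{e:cum}, its variance is $O(L^{-1}+n^{-1})$. The argument applies simultaneously to finitely many values of $t$, so it identifies the limit.
\end{proof}

\subsection{Passing to the flow}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Start the flow at $(y,u)\in\Omega$, and let $k=k(t)$ be its number of returns to the base by time $t$. Then $k\le1+t/\min\tau$. Splitting the integrals at the return times gives
\[
v_t=V_k(y)+O(1),\qquad I_t^{ij}=\VV_k^{ij}(y)+S_kJ(v^i,v^j)(y)+O(1+|V_k(y)|).
\]
For $t\ge1$, the maximal bounds in Lemma~\ref{lem:base} imply condition (b) of Theorem~\ref{thm:KM}. For $t\le1$ that condition is trivial.

Under $\mu^\tau$, the point $y$ has law $\tau\mu/\bar\tau$. Replacing $y$ by $fy$ changes the process in Lemma~\ref{lem:base} by an amount that tends to zero in probability. By Eagleson's theorem \cite{Zw}, such a process has the same limit under every probability measure that is absolutely continuous with respect to the ergodic measure $\mu$. By the ergodic theorem, almost surely and locally uniformly in $t$,
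\[
\frac{k(nt)}n\to\frac t{\bar\tau},\qquad\frac1nS_{k(nt)}J(v^i,v^j)\to\frac t{\bar\tau}\int J(v^i,v^j)\,d\mu .
\]
Condition (a) follows, with $W(t)=\widetilde W(t/\bar\tau)$ and with $\auto$ as in (ii). Theorem~\ref{thm:KM} completes the proof.
\end{proof}

\end{document}
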